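\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ass}[thm]{Assertion}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\diam}{diam}
\def\N{{\mathbb N}}
\def\V{{\mathcal V}}

\begin{document}

\title[Decomposition complexity and property A]{Straight decomposition
complexity, random radii, and Yu's property A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dranishnikov and Zarichnyi proved in~\cite{DZ} that metric spaces of straight
finite decomposition complexity have property A. We prove this theorem by a
short counting argument. It applies to all metric spaces and produces the
finite sets in Yu's definition directly, with no partitions of unity.
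\end{abstract}

\maketitle

\section{Introduction}

Property A was defined by Yu in his work on the coarse Baum--Connes
conjecture~\cite{Yu}. One way to verify it is to cut the space into bounded
pieces that are arranged in well separated families. This works for spaces of
finite asymptotic dimension~\cite{HR}, for spaces with asymptotic
property~C~\cite{Dr}, and for spaces of finite decomposition complexity
(FDC)~\cite{GTY}. Dranishnikov and Zarichnyi~\cite{DZ} found a common
weakening of these conditions, straight finite decomposition complexity (sFDC).
Their main theorem is the implication
$$
sFDC\ \Rightarrow\ property\ A
$$
for metric spaces, with no assumption of bounded geometry.

The proof in~\cite{DZ} embeds the space in a geodesic one and estimates the
Lipschitz constants of a tower of maps to probability measures.
Dydak~\cite{Dy1} gave a second proof, by extending partitions of unity. The
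simplest proofs known to us are a later one by Dydak~\cite{Dy2} and one by
Davila~\cite{Da}, who builds on work of Ozawa~\cite{Oz}. Both also treat
conditions more general than sFDC, and both glue partitions of unity in the
manner of Dadarlat and Guentner~\cite{DG}. First, each decomposition is
thickened to a cover with a large Lebesgue number. Second, each cover is given a
partition of unity whose variation in $\ell_1$ is shown to be small. Third,
these partitions of unity are multiplied, and the variation of the product is
estimated by induction. A fourth step is needed to get from functions to Yu's
finite sets. For bounded geometry it is a lemma of Higson and Roe~\cite{HR};
for the general case see~\cite{Dy1}.

The proof in Section 3 needs none of these four steps. We regard the
decompositions as a tree in which every piece has red and blue children, and
we choose radii $t_1<\dots<t_n$. A point $x$ goes down the tree, taking at
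step $i$ a child that meets the ball $B(x,t_i)$, a red one if possible. Two
nearby points can part at step $i$ for only a few values of $t_i$, so for most
choices of the radii they reach the same leaf. Yu's set $A_x$ is the list of
the leaves reached by $x$, one for each choice of the radii.

The devices that we combine have been used before. Cutting repeatedly along
level sets of distance functions goes back to Klein, Plotkin, and
Rao~\cite{KPR}. A random radius, with overlaps settled by an order of priority,
is used by Calinescu, Karloff, and Rabani~\cite{CKR}, and an average over radii
appears in~\cite{Oz}. Naor and Silberman~\cite[Lemma 5.1]{NS} turn covers of a
space of finite Nagata dimension into random partitions. For graphs of bounded
degree, Elek~\cite{El} derives property A from random partitions. What we add is
the rule of descent, which makes these ideas apply to a whole tower of
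decompositions at once. No result of the cited papers is used in the proof.

\section{Preliminaries}

Let $(X,d)$ be a metric space. We write $B(x,r)$ for the open ball. Thus
$B(x,r)$ meets a nonempty set $U$ exactly when $d(x,U)<r$. A family $\V$ of
nonempty subsets of $X$ is {\em $R$-disjoint} if its distinct members are at
distance greater than $R$. We put $\mesh\V=\sup_{V\in\V}\diam V$.

\begin{defin}[\cite{DZ}]\label{sfdc}
The space $X$ has {\em sFDC} if each sequence $0<R_1<R_2<\dots$ admits finitely
many families $\V_0=\{X\},\V_1,\dots,\V_n$ of nonempty subsets of $X$ such that
\begin{enumerate}
\item for $i=1,\dots,n$, each $V\in\V_{i-1}$ is the union of the members of two
$R_i$-disjoint subfamilies of $\V_i$;
\item $\mesh\V_n<\infty$.
\end{enumerate}
\end{defin}

With the indexing of~\cite{DZ}, the number $R_1$ serves for the first two
decompositions. That version, applied to $R_2<R_3<\dots$, gives the one above.

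\begin{defin}[\cite{Yu}]\label{A}
A discrete metric space $X$ has {\em property A} if, given $\varepsilon,R>0$,
one can find $S>0$ and nonempty finite sets $A_x\subset B(x,S)\times\N$,
$x\in X$, with
$$
\frac{\#(A_x\,\Delta\,A_y)}{\#(A_x\cap A_y)}\le\varepsilon
\qquad\text{whenever } d(x,y)<R.
$$
For a general metric space we require, as in~\cite{DZ}, that some coarsely dense
discrete subspace have this property.
\end{defin}

A maximal subset of $X$ with all mutual distances at least $1$ is discrete and
coarsely dense. It inherits sFDC from $X$: intersect every set in
Definition~\ref{sfdc} with it and discard the empty intersections. So it is
enough to construct the sets $A_x$ for every space with sFDC.

\section{Straight finite decomposition complexity and property A}

\begin{thm}[Dranishnikov--Zarichnyi]\label{main}
Every metric space with sFDC has property A.
\end{thm}

\begin{proof}
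Let $X$ have sFDC and let $\varepsilon,R>0$. We may assume that $R$ is an
integer. Fix an integer $N\ge 1+2/\varepsilon$, put $L_i=2^iNR$, and take
$\V_0,\dots,\V_n$ from Definition~\ref{sfdc} for the sequence $R_i=5L_i$. For
each $i$ and each $V\in\V_{i-1}$ fix two subfamilies of $\V_i$ as in (1), and
call their members the {\em red} and the {\em blue children} of $V$. (A set in
both subfamilies counts as red only.) Consider the finite set
$$
T=\{(t_1,\dots,t_n)\in\N^n\mid L_i\le t_i<2L_i\text{ for all } i\}.
$$
Every $t\in T$ satisfies $t_1<\dots<t_n$. If $d(x,y)<R$, then
$B(x,t_i)\cup B(y,t_i)$ has diameter at most $2t_i+R<R_i$. Hence, for every
$V\in\V_{i-1}$,
\begin{equation}\label{one}
B(x,t_i)\cup B(y,t_i)\ \text{ meets at most one child of $V$ of each color.}
\end{equation}

{\bf Descent.} For $x\in X$ and $t\in T$ put $V_0(x,t)=X$, and for
$i=1,\dots,n$ apply the following rule:
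\begin{quote}
$V_i(x,t)$ is the child of $V_{i-1}(x,t)$ that meets $B(x,t_i)$; if there are
two, take the red one.
\end{quote}
At most one child of each color qualifies, by~\eqref{one} with $y=x$. At least
one child qualifies, since $V_{i-1}(x,t)$ is the union of its children and
either contains $x$ (if $i=1$) or meets the smaller ball $B(x,t_{i-1})$. Note
that $V_i(x,t)$ depends only on $x$ and $t_1,\dots,t_i$.

\begin{ass}\label{count}
If $d(x,y)<R$, then $V_n(x,t)\ne V_n(y,t)$ for at most $\#T/N$ elements $t\in T$.
\end{ass}

\begin{proof}
Say that $x$ and $y$ {\em part at step $i$} if $V_{i-1}(x,t)=V_{i-1}(y,t)$ and
$V_i(x,t)\ne V_i(y,t)$. Fix $i$ and all coordinates of $t$ except $t_i$. We count
the values of $t_i$ for which the points part at step $i$.

The sets $V_{i-1}(x,t)$ and $V_{i-1}(y,t)$ do not depend on $t_i$, and we may
assume that they are the same set $V$. Let $U$ be the union of the red children
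of $V$. By~\eqref{one}, the points part only if they take children of different
colors, that is, only if exactly one of $B(x,t_i)$ and $B(y,t_i)$ meets $U$. In
this case $U\ne\emptyset$ and $t_i$ lies between $d(x,U)$ and $d(y,U)$. These two
numbers differ by less than $R$, so this leaves at most $R$ of the $L_i$ values
of $t_i$.

Therefore the proportion of $t\in T$ for which $x$ and $y$ part at some step is
at most $\sum_{i=1}^n R/L_i<1/N$.
\end{proof}

{\bf The sets $A_x$.} Choose a point $p(V)$ in each $V\in\V_n$, identify $T$ with
a subset of $\N$, and define
$$
A_x=\{\,(p(V_n(x,t)),\,t)\mid t\in T\,\}.
$$
Since $V_n(x,t)$ meets $B(x,t_n)$, we have $A_x\subset B(x,S)\times\N$ for
$S=2L_n+\mesh\V_n$. Each $A_x$ has exactly $\#T$ elements. If $d(x,y)<R$, then
$\#(A_x\cap A_y)\ge(1-1/N)\#T$ by Assertion~\ref{count}, and so
\[
\frac{\#(A_x\,\Delta\,A_y)}{\#(A_x\cap A_y)}\le\frac{2/N}{1-1/N}
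=\frac{2}{N-1}\le\varepsilon.\qedhere
\]
\end{proof}

\begin{rem}
The construction does not use discreteness, and it also gives the $\ell_1$ form
of property A on the whole of $X$. The probability measure
$\xi_x=\frac1{\#T}\sum_{t\in T}\delta_{p(V_n(x,t))}$ is supported in $B(x,S)$,
and Assertion~\ref{count} gives $\|\xi_x-\xi_y\|_1\le 2/N$ for $d(x,y)<R$.
\end{rem}

\begin{rem}
Suppose that Definition~\ref{sfdc} allows $k_i$ subfamilies at step $i$, where
the sequence $(k_i)$ is fixed before $(R_i)$. This condition is called countable
asymptotic dimension in~\cite{Dy1} and weak sFDC in~\cite{RR}.
Dydak~\cite{Dy1} showed that it implies property A, and the proof above gives
this as well. Put $L_i=2^ik_1\cdots k_iNR$, number the colors, and take for
$V_i(x,t)$ the child of least color that meets $B(x,t_i)$. If $x$ and $y$ part at
step $i$, then for some color $j$ exactly one of the two balls meets the union of
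the children of color $j$. This happens for at most $k_iR$ values of $t_i$, and
$\sum_{i=1}^n k_iR/L_i<1/N$. The rest is unchanged.
\end{rem}

\end{document}
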